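\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\def\R{\mathbb R}
\def\TT{\mathcal T}
\def\UU{\mathcal U}
\def\SS{\mathcal S}
\def\XX{\mathcal X}
\def\RR{\mathcal R}
\def\VV{\mathcal V}
\def\CC{\mathcal C}
\def\FF{\mathcal F}
\def\NN{\widetilde{\mathcal N}}
\def\Net{\mathfrak N}
\def\eps{\varepsilon}
\def\diam{{\rm diam}}
\def\norm#1#2{\|#1\|_{#2}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Multilevel Schwarz preconditioning for elasticity on arbitrary domains]{Almost-linear multilevel Schwarz preconditioning\\ for linear elasticity on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a local multilevel Schwarz preconditioner for linear elasticity in any dimension $d\ge2$.
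The body is given by a stiffly connected quasi-uniform mesh of $n$ simplices, which may be refined locally to $N$ simplices.
We prove a bound on the condition number that does not depend on the refinement or on the shape, topology, or Korn constant of the body.
The randomized setup and each application take $O(N)+n^{1+o(1)}$ operations.
In particular, stiffly connected trusses in the plane and in space can be solved to accuracy $\delta$ in $n^{1+o(1)}\log(1/\delta)$ operations.
\end{abstract}
\maketitle

\section{Introduction}

On a fixed domain, multilevel methods solve elliptic finite element equations at a cost proportional to the number of unknowns.
We refer to \cite{BY93,Osw94} for uniform refinement and to \cite{CNX12,FHMP26} for adaptive refinement.
These results carry over to linear elasticity through Korn's inequality.
The constants then depend on the body, and the problem on the initial mesh still has to be solved.
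This is a serious restriction for foams, bone, or lattice structures, where the initial mesh is large because it must resolve the geometry.
Even for a strip of $n$ triangles clamped at one end, preconditioning by the vector Laplacian leaves a condition number of order $n^2$.

For scalar diffusion, the difficulty has been overcome.
Finite element matrices are spectrally equivalent to graph Laplacians \cite{BHV08}, and these can be inverted in nearly linear time on every graph \cite{ST14,KS16}.
This theory extends to connection Laplacians with unitary transitions \cite{KLP16}, but these do not include elasticity.
Indeed, Kyng and Zhang \cite{KZ17} showed that trusses without geometric restrictions are essentially as hard as general linear systems.
Attention has therefore centered on \emph{stiffly connected} meshes of $n$ well-shaped simplices of comparable size, i.e., on bodies without hinges.

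In the plane, Daitch and Spielman \cite{DS07} solve such systems in $n^{5/4+o(1)}$ operations, using the fretsaw extensions of Shklarski and Toledo \cite{ST08}.
In space, Kyng, Peng, Schwieterman, and Zhang \cite{KPSZ18} need $O(k^{1/3}n^{5/3})$ operations for unions of $k$ convex pieces of bounded aspect ratio.
Here, we omit the factor for the accuracy.
Nested dissection \cite{LRT79} takes $O(n^{3/2})$ operations in the plane and $O(n^2)$ in space.
Fast matrix multiplication with exponent $\omega$ lowers these exponents to $\omega/2$ and $2\omega/3$.
Aggregation, agglomeration, and spectral coarse spaces \cite{VMB96,SDH14,KS22,BM26} are successful on complicated geometries, and \cite{GHM24} analyzes a two-level method for networks that are homogeneous and well connected on a coarse scale.
We are not aware of an almost-linear bound on the total cost for all stiffly connected meshes, in two or in three dimensions.

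In this work, we prove such a bound in every dimension.
If the initial mesh has $n$ elements and its local refinement has $N$ elements, then relative accuracy $\delta$ in the energy norm is reached with
\begin{align}\label{eq:intro}
O\Big(\big(N+n\,e^{C\sqrt{\log n\,\log\log n}}\,\big)\log(1/\delta)\Big)
\end{align}
operations.
The constants depend only on the dimension, the element shapes, and the bounds on the material law.

For the local refinement, we follow the preconditioner of F\"uhrer, Gantner, Praetorius, and Schimanko \cite{FGPS19} for boundary elements.
There, a level contributes only the unknowns next to the nodes that distinguish it from the preceding level, which keeps the total size of all levels small.
A second operator is then treated by expressing its energy, through a derivative, as an energy that is already understood.
We use the first idea, and our reduction to scalar energies below loosely resembles the second.
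Above the initial mesh, their splitting and its stability proof apply once rigid motions are removed element by element.

The main task is to continue the hierarchy \emph{below} the initial mesh, where the body has no coarser triangulation.
We attach a rigid motion to each element.
The energy becomes that of a network whose edges penalize jumps of the displacement and $\ell$ times the jumps of its derivative, where $\ell$ is the mesh-size.
Replacing $\ell$ by $H\ell$ changes the energy by a factor of at most $H^2$.
On each box of side $H\ell$, the stiffened energy is a sum of \emph{scalar} Dirichlet energies of the displacement and its derivative.
Hence, the next level only needs the nodes next to the box boundaries, and it is again a network, smaller by a factor of order $H/\log n$.
A Chebyshev iteration makes up for the stiffening with $O(H)$ visits of that level.
The two powers of $H$ cancel, so that each level loses only a logarithmic factor.

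Several ingredients are known.
Elementwise rigid motions are used in \cite{Bre04,DS07,ST08}, and networks with displacements and rotations at the nodes in \cite{KS22}.
Auxiliary spaces are treated in \cite{Xu96}, recursive Chebyshev iterations in \cite{AV89,ST14}, sparsification on the pieces of a partition in \cite{KM07}, and shifted boxes in \cite{HM85}.
The scalar algorithms are those of \cite{KS16,DKP17}.
Our contribution is the stiffening step, together with a class of networks that is closed under the resulting coarsening.

\medskip
\noindent\textbf{Model problem.}
Let $\Omega\subset\R^d$ be a polyhedral body that is clamped on a possibly empty part $\Gamma_D$ of its boundary.
With $\eps(u):=(\nabla u+\nabla u^\top)/2$ and a bounded, uniformly positive elasticity tensor $\mathbb C$, the displacement $u$ vanishes on $\Gamma_D$ and satisfies
\begin{align}\label{eq:model}
\int_\Omega\mathbb C\eps(u):\eps(v)\,dx=f(v)\quad\text{for all $v$ that vanish on }\Gamma_D.
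\end{align}
We discretize \eqref{eq:model} by continuous piecewise affine functions.

\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:prelim} introduces meshes, energies, and rigid-body networks, and Section~\ref{sec:aux} collects auxiliary results.
Section~\ref{sec:network} contains the preconditioner for networks (Theorem~\ref{thm:network}).
In Section~\ref{sec:elast}, we combine it with local multilevel diagonal scaling to treat elasticity (Theorem~\ref{thm:main}).
Section~\ref{sec:solver} derives \eqref{eq:intro} and the result for trusses (Corollaries~\ref{cor:solver} and~\ref{cor:truss}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The symbols $\lesssim$ and $\simeq$ hide constants that depend only on $d$ and on the parameter $\kappa$ introduced below.
Matrices carry the Frobenius norm.
We identify a symmetric matrix $A$ with the quadratic form $A(x):=x^\top Ax$, and $A\le B$ refers to these forms.
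For $m\ge16$, we set
\[
\tau(m):=\exp\big(\sqrt{\log m\,\log\log m}\,\big)=m^{o(1)}.
\]
Costs are counted in exact real arithmetic, including square roots and rounding to integers.

\subsection{Initial mesh}
Let $d\ge2$, and let $\TT_0$ be a conforming mesh of $n\ge16$ closed $d$-simplices in $\R^d$.
The interior of their union is $\Omega$.
A \emph{face} is a subsimplex of dimension $d-1$.
A set of elements is \emph{face-connected} if any two of them are joined by a chain in this set whose consecutive members share a face.
After scaling the coordinates, we suppose the following, with some $\kappa\ge1$.
\begin{enumerate}[(M1)]
\item Each $T\in\TT_0$ satisfies $\diam(T)\le1/2$ and $|T|\ge\kappa^{-1}$.
\item $\TT_0$ is face-connected, and so is the set of elements that contain any given vertex.
\end{enumerate}
Condition (M2) is stiff connectivity in the sense of \cite{DS07}.
The set $\Gamma_D$ is a union of boundary faces of $\TT_0$.
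Nodes outside $\Gamma_D$ are called \emph{free}.

\subsection{Admissible meshes}\label{sec:meshes}
An admissible mesh $\TT$ is either $\TT_0$ itself or a conforming refinement of $\TT_0$ by the bisection rule of \cite{Ste08}, given with its refinement history.
We write $N:=\#\TT$.
Only if $\TT\ne\TT_0$, we suppose in addition:
\begin{enumerate}[(M3)]
\item[(M3)] $\TT_0$ satisfies the matching condition of \cite{Ste08}, and the elements that contain any given subsimplex of $\TT_0$ are face-connected.
\end{enumerate}
The second part of (M3) follows from (M2) if $d=2$, and it holds for every Lipschitz domain, whatever its Lipschitz constant.
By \cite{Ste08}, the descendants of generation $j$ form a conforming mesh $\UU_j$.
Its elements have diameter $\simeq h_j:=2^{-j/d}$ and volume $\simeq h_j^d$.

Let $J$ be the largest generation in $\TT$.
For $0\le j\le J$, let $\TT_j$ consist of the elements of $\TT$ of generation at most $j$ and the ancestors of generation $j$ of the remaining ones.
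Thus $\TT_J=\TT$, and $\TT_j$ arises from $\TT_{j-1}$ by bisecting some elements of generation $j-1$.

Each $\TT_j$ is conforming.
It suffices to check this for two elements $K\in\TT_j\cap\TT$ and $K'\in\TT_j\cap\UU_j$.
Since $K'$ is a union of elements of $\TT$, the intersection $K\cap K'$ is a union of subsimplices of $K$.
Since $K$ is a union of elements of $\UU_j$, it is also a union of subsimplices of $K'$.
Being convex, it is a subsimplex of both.

By (M1)--(M3), the elements of $\TT_j$ or $\UU_j$ that contain a given node are face-connected and bounded in number.
Hence, the generations of touching elements differ by at most a constant that depends only on $d$ and $\kappa$.

\subsection{Ansatz spaces and energy}
Let $\SS_D(\TT)$ be the space of continuous piecewise affine functions that vanish on $\Gamma_D$, and let $\XX:=\SS_D(\TT)^d$.
We consider any symmetric bilinear form $a_0$ with a sparse stiffness matrix and
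\begin{align}\label{eq:a0}
\kappa^{-1}\norm{\eps(v)}{L^2(\Omega)}^2\le a_0(v,v)\le\kappa\,\norm{\eps(v)}{L^2(\Omega)}^2\quad\text{for all }v\in\XX.
\end{align}
Let $\RR$ be the space of rigid motions, i.e., of affine maps $r:\R^d\to\R^d$ with skew-symmetric gradient.
Its dimension is $p:=d(d+1)/2$.
For $x\in\R^d$ and $\ell>0$, define
\[
|r|_{x,\ell}^2:=|r(x)|^2+\ell^2|\nabla r|^2.
\]
Set $\theta:=2d+1$.
Since $r(y)=r(x)+\nabla r\,(y-x)$, we have
\begin{align}\label{eq:base}
|r|_{y,\ell}^2\le\theta\,|r|_{x,\ell}^2\quad\text{if }|x-y|_\infty\le\ell,
\qquad
|r|_{x,\ell}\le|r|_{x,H\ell}\le H|r|_{x,\ell}\quad\text{if }H\ge1.
\end{align}
For $T\in\TT_0$ with barycenter $x_T$, let $\rho_Tv\in\RR$ have the same means of $v$ and of $\nabla v-\nabla v^\top$ over $T$ as $v$.
Korn's inequality on a single well-shaped simplex reads (see, e.g., \cite{Bre04})
\begin{align}\label{eq:korn}
\norm{v-\rho_Tv}{H^1(T)}\lesssim\norm{\eps(v)}{L^2(T)}.
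\end{align}
We use no other Korn inequality.

If $\Gamma_D\ne\emptyset$, set $a:=a_0$, and let $\TT_D$ consist of the elements of $\TT_0$ with a face in $\Gamma_D$.
Otherwise, fix $T_*\in\TT_0$, set $\TT_D:=\{T_*\}$, and define the symmetric form $a$ by
\[
a(v,v):=a_0(v,v)+|\rho_{T_*}v|_{x_{T_*},1}^2.
\]
In both cases, $a$ is positive definite on $\XX$, and we seek $u\in\XX$ with
\begin{align}\label{eq:discrete}
a(u,v)=f(v)\quad\text{for all }v\in\XX.
\end{align}
If $\Gamma_D=\emptyset$ and $f$ vanishes on $\RR$, testing with $v\in\RR$ gives $\rho_{T_*}u=0$.
Then $u$ solves the pure traction problem for $a_0$.

\subsection{Rigid-body networks}
A \emph{network} $\Net$ of scale $\ell>0$ consists of a finite set $\VV$ of nodes with positions $x_v\in\R^d$, an additional \emph{ground} node $o$, and a connected loop-free multigraph on $\VV\cup\{o\}$ with edge weights $w_e>0$.
We require that
\[
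|x_u-x_v|_\infty\le\ell\quad\text{for each edge that joins }u,v\in\VV.
\]
For each edge $e$, let $x_e$ be the position of one of its endpoints in $\VV$.
The energy of $r\in\RR^\VV$ is
\begin{align}\label{eq:network}
A(r):=\sum_{e=\{u,v\}}w_e\,|r_u-r_v|_{x_e,\ell}^2,\qquad\text{where }r_o:=0.
\end{align}
Connectivity is equivalent to $A$ being positive definite, and it implies that $\#\VV$ is at most the number of edges.
Nothing is assumed about planarity, node degrees, or the density of the positions.

\subsection{Additive Schwarz operators}
Let $B_i$ be symmetric positive definite matrices, and let $R_i$ be linear maps whose ranges together span the whole space.
Then $B:=\sum_iR_iB_iR_i^\top$ is positive definite, and
\begin{align}\label{eq:schwarz}
B^{-1}(v)=\min\Big\{\sum_iB_i^{-1}(v_i)\,:\,v=\sum_iR_iv_i\Big\};
\end{align}
see, e.g., \cite{Xu96,TW05}.

\section{Auxiliary results}\label{sec:aux}

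\subsection{Uniform meshes}
For $T\in\TT_0$, let $Q_j$ be the $L^2(T)$-orthogonal projection onto the continuous piecewise affine functions on $\UU_j|_T$, and let $Q_{-1}:=0$.
For each finite sum $w=\sum_jw_j$ with $w_j$ in the range of $Q_j$, the classical multilevel norm equivalence \cite{BY93,Osw94} states that
\begin{align}\label{eq:bpx}
\sum_{j\ge0}h_j^{-2}\norm{(Q_j-Q_{j-1})w}{L^2(T)}^2\lesssim\norm{w}{H^1(T)}^2\lesssim\sum_{j\ge0}h_j^{-2}\norm{w_j}{L^2(T)}^2.
\end{align}
The constants are uniform in $T$, by affine transformation to a reference simplex.

\begin{lemma}\label{lem:uniform}
For $w\in\SS_D(\TT)$ and $0\le i\le J$, there exist $g_i\in\SS_D(\UU_i)$ such that
\[
\sum_{i=0}^Jh_i^{-2}\norm{w-g_i}{L^2(\Omega)}^2\lesssim\norm{w}{H^1(\Omega)}^2.
\]
\end{lemma}

\begin{proof}
Let $\widetilde g_i$ equal $Q_iw$ on each $T\in\TT_0$.
At each free node of $\UU_i$, let $g_i$ take the value of $\widetilde g_i$ from one adjacent element.
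The elements around a node are face-connected, and each node in $\Gamma_D$ lies on a face in $\Gamma_D$.
Hence, the nodal values of $g_i-\widetilde g_i$ are sums of boundedly many jumps of $\widetilde g_i$ across faces and values of $\widetilde g_i$ on faces in $\Gamma_D$.
Since $w$ is continuous and vanishes on $\Gamma_D$, scaling gives
\[
\norm{g_i-\widetilde g_i}{L^2(\Omega)}^2\lesssim h_i\sum_{T\in\TT_0}\norm{w-Q_iw}{L^2(\partial T)}^2.
\]
On $T$, write $w-Q_iw=\sum_{k>i}w_k$ with $w_k:=(Q_k-Q_{k-1})w$.
The inverse estimate $\norm{w_k}{L^2(\partial T)}\lesssim h_k^{-1/2}\norm{w_k}{L^2(T)}$ yields
\[
h_i^{-2}\norm{w-g_i}{L^2(\Omega)}^2\lesssim\sum_{T\in\TT_0}\Big(\sum_{k>i}(h_k/h_i)^{1/2}\,h_k^{-1}\norm{w_k}{L^2(T)}\Big)^2.
\]
We sum over $i$ and apply Young's convolution inequality and \eqref{eq:bpx}.
\end{proof}

\subsection{Scott--Zhang-type projection}
Let $\varphi_{j,z}$ be the hat function of $\TT_j$ at the node $z$.
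Let $\NN_0$ be the set of free nodes of $\TT_0$.
For $j\ge1$, let $\NN_j$ be the set of free vertices of the elements in $\TT_j\setminus\TT_{j-1}$.
The bisection forest has at most $2N$ elements, so that $\sum_j\#\NN_j\lesssim N$.

The next proof follows \cite[Sections~3.1 and~4.1]{FGPS19}.
The point is that its constant does not depend on $\Omega$.

\begin{lemma}\label{lem:local}
Each $w\in\SS_D(\TT)$ can be written as $w=\sum_{j=0}^J\sum_{z\in\NN_j}c_{j,z}\varphi_{j,z}$ with
\[
\sum_{j=0}^J\sum_{z\in\NN_j}h_j^{d-2}|c_{j,z}|^2\lesssim\norm{w}{H^1(\Omega)}^2.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1:}
We define projections in the manner of \cite{SZ90}.
For each free node $z$ of $\TT_j$, choose $K_j(z)\in\TT_j$ containing $z$.
Take $K_j(z)=K_{j-1}(z)$ whenever the latter is defined and has not been bisected.
Define $I_jw\in\SS_D(\TT_j)$ by letting $(I_jw)(z)$ be the value at $z$ of the $L^2(K_j(z))$-projection of $w$ onto the affine functions.
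Set $I_{-1}:=0$.

If a free node $z$ of $\TT_j$ is not in $\NN_j$, then no element containing $z$ is new, and hence $(I_jw)(z)=(I_{j-1}w)(z)$.
Since $I_Jw=w$, the coefficients $c_{j,z}:=((I_j-I_{j-1})w)(z)$ give a representation of the required form.
Scaling shows that $\sum_z|c_{0,z}|^2\lesssim\norm{w}{L^2(\Omega)}^2$.

\noindent\textbf{Step 2:}
Let $j\ge1$ and $z\in\NN_j$.
Then $z$ lies in some $K\in\TT_{j-1}\setminus\TT_j$.
Let $\omega(K)$ be the union of the elements of $\TT_{j-1}$ that touch $K$.
These have generation at least $i:=\max\{j-C_0,0\}$, where $C_0$ depends only on $d$ and $\kappa$.
Thus, the function $g_i$ from Lemma~\ref{lem:uniform} is affine on each of them, and $(I_jg_i)(z)=g_i(z)=(I_{j-1}g_i)(z)$.
Scaling gives
\[
h_j^d|c_{j,z}|^2=h_j^d\big|\big((I_j-I_{j-1})(w-g_i)\big)(z)\big|^2\lesssim\norm{w-g_i}{L^2(\omega(K))}^2.
\]
For fixed $j$, the patches have bounded overlap.
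Since $h_i\simeq h_j$, summation and Lemma~\ref{lem:uniform} finish the proof.
\end{proof}

\subsection{Transfer to a network}\label{sec:transfer}
Let $\Net_\Omega$ be the network of scale $1$ with nodes $T\in\TT_0$ at the positions $x_T$ and with unit weights.
Its edges join elements that share a face, and they join each $T\in\TT_D$ to the ground.
It is connected by (M2) and has at most $(d+2)n$ edges.
We denote its energy by $A_\Omega$.

For each free node $z$ of $\TT_0$, fix $T(z)\in\TT_0$ containing $z$.
For $r\in\RR^{\TT_0}$, define $\Pi r\in\SS_D(\TT_0)^d\subseteq\XX$ by $(\Pi r)(z):=r_{T(z)}(z)$.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}[\rm(i)]
\item Each $r\in\RR^{\TT_0}$ satisfies $a(\Pi r,\Pi r)\lesssim A_\Omega(r)$.
\item For $v\in\XX$ and $r:=(\rho_Tv)_{T\in\TT_0}$, we have $A_\Omega(r)+\norm{v-\Pi r}{H^1(\Omega)}^2\lesssim a(v,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
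\textbf{Step 1:}
Let $z$ be a vertex of $T\in\TT_0$.
If $z$ is free, (M2) provides a path of bounded length from $T$ to $T(z)$ through elements containing $z$.
If $z\in\Gamma_D$, there is such a path to an element of $\TT_D$, which we continue to the ground.
In both cases, $(\Pi r)(z)-r_T(z)$ is, up to signs, the sum of the differences of $r$ along this path, evaluated at $z$.
Each edge is used for boundedly many pairs $(T,z)$.
As $\Pi r-r_T$ is affine on $T$, \eqref{eq:base} gives
\begin{align}\label{eq:Pi}
\sum_{T\in\TT_0}\norm{\Pi r-r_T}{H^1(T)}^2\lesssim A_\Omega(r).
\end{align}
Since $\eps(r_T)=0$, this bounds $a_0(\Pi r,\Pi r)$.
If $\Gamma_D=\emptyset$, we also use $\rho_{T_*}\Pi r=r_{T_*}+\rho_{T_*}(\Pi r-r_{T_*})$ and the ground edge at $T_*$.
This proves (i).

\noindent\textbf{Step 2:}
A skew-symmetric matrix that vanishes on a hyperplane is zero.
By (M1) and compactness, $|s|_{x_T,1}\lesssim\norm{s}{L^2(F)}$ for all $s\in\RR$ and all faces $F$ of $T$.
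If $T$ and $T'$ share the face $F$, the trace inequality and \eqref{eq:korn} thus yield
\[
|r_T-r_{T'}|_{x_T,1}\lesssim\norm{r_T-v}{L^2(F)}+\norm{v-r_{T'}}{L^2(F)}\lesssim\norm{\eps(v)}{L^2(T\cup T')}.
\]
If $F\subseteq\Gamma_D$, the same argument gives $|r_T|_{x_T,1}\lesssim\norm{\eps(v)}{L^2(T)}$.
If $\Gamma_D=\emptyset$, the energy of the ground edge is part of $a(v,v)$.
Hence, $A_\Omega(r)\lesssim a(v,v)$.
Together with \eqref{eq:korn} and \eqref{eq:Pi}, this proves (ii).
\end{proof}

\subsection{Graph Laplacians}
The Laplacian of a weighted graph is the form $L(x):=\sum_{e=\{u,v\}}w_e(x_u-x_v)^2$.
Its Schur complement onto a set $\CC$ of \emph{terminals} is
\[
S(y):=\min\{L(x):x|_\CC=y\}.
\]
We use two published algorithms.
The bounds below are weaker than the original ones, and $c$ denotes an absolute constant.

\begin{theorem}\label{thm:cited}
Let $L$ be the Laplacian of a connected graph with $m\ge1$ edges and weights in $[U^{-1},U]$, and let $0<\eta<1/2$.
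With probability at least $1-\eta$, each of the following is computed with $O(m\log^c(mU/\eta))$ operations.
\begin{enumerate}[\rm(i)]
\item {\rm\cite{KS16}} A permuted Cholesky factorization, with $O(m\log^c(m/\eta))$ nonzero entries, of a matrix $\widetilde L$ with $\frac23L\le\widetilde L\le\frac43L$.
\item {\rm\cite{DKP17}} For given $\CC$, a weighted graph on $\CC$ with $O(\#\CC\log(m/\eta))$ edges whose Laplacian $\widetilde S$ satisfies $\frac34S\le\widetilde S\le\frac43S$.\hfill$\square$
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:scalar}
Let $M\ge16$.
Consider a multigraph with at most $m\le M$ edges, at most $2m$ vertices, and weights in $[U^{-1},U]$.
Suppose that each component contains a terminal.
Let $\FF$ be the set of non-terminals, and let $t$ be the number of terminals in components with at least two terminals.
With probability at least $1-M^{-2}$, we obtain the following with $O(m\log^c(MU))$ operations.
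\begin{enumerate}[\rm(i)]
\item A graph on $\CC$ whose Laplacian satisfies $\frac12S\le\widetilde S\le2S$.
It has at most $c\,t\log M$ edges, each of which joins two terminals of one component.
Its weights lie in $[1/U',U']$ with $U':=cM^3U$.
\item A symmetric operator $Z$ with $\frac12L_{\FF\FF}^{-1}\le Z\le\frac32L_{\FF\FF}^{-1}$.
\item A linear operator $E$ with $(Ey)|_\CC=y$ and $L(Ey)\le2S(y)$.
\end{enumerate}
Applying $Z$, $E$, or $E^\top$ takes $O(m\log^c(MU))$ operations.
\end{proposition}

\begin{proof}
We call Theorem~\ref{thm:cited} at most $m+1$ times, with $\eta:=M^{-4}$.
Let ${\rm osc}(y)$ be the oscillation of $y$ over the terminals of a component.
The Cauchy--Schwarz inequality along a path in each component gives
\begin{align}\label{eq:osc}
\sum_{\rm components}{\rm osc}(y)^2\le mU\,S(y).
\end{align}

\noindent\textbf{Step 1:}
Apply Theorem~\ref{thm:cited}(ii) to each component with at least two terminals.
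This gives $\widetilde m\le c\,t\log M$ edges in total.
Delete those of weight less than $(4\widetilde mmU)^{-1}$.
By \eqref{eq:osc}, this lowers the energy by at most $S(y)/4$.
Testing with the indicator of a terminal shows that all weights are at most $2mU$.
This proves (i).

\noindent\textbf{Step 2:}
Merge all terminals into one vertex.
The resulting graph is connected, and $L_{\FF\FF}$ is its Laplacian with the row and column of that vertex deleted.
Apply Theorem~\ref{thm:cited}(i), delete the same row and column of $\widetilde L$, and let $Z$ be the inverse.
To apply $Z$, we complete the right-hand side to one with sum zero, solve with the factorization, and subtract the value at the merged vertex.
This proves (ii).

\noindent\textbf{Step 3:}
Extend $y$ to $\FF$ by its value at one fixed terminal per component.
By \eqref{eq:osc}, this extension $x$ satisfies $L(x)\le m^2U^2S(y)$.
If $x^*$ is the minimizing extension, then $L(x)=S(y)+L(x-x^*)$.
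Each update $x_\FF\leftarrow x_\FF-Z(Lx)_\FF$ reduces $L(x-x^*)$ by at least the factor $4$.
Let $Ey$ be the result of $\lceil\log_2(mU)\rceil$ updates.
Then (iii) holds, and $E^\top$ is applied by performing the transposed steps in reverse order.
\end{proof}

\section{Multilevel Schwarz preconditioner for rigid-body networks}\label{sec:network}

Let $\Net_0$ be a network of scale $\ell_0$ with at most $m\ge16$ edges and weights in $[U^{-1},U]$.
With the constant $c$ from Proposition~\ref{prop:scalar}, set
\begin{align}\label{eq:param}
C_1:=d(1+4c),\qquad H:=\lceil C_1\tau(m)\log m\rceil,\qquad\nu:=10\,\theta^2H.
\end{align}
We construct networks $\Net_k$ of scale $H^k\ell_0$, with node sets $\VV_k$, edge numbers $m_k$, and energies $A_k$.
Suppose that $\Net_k$ is given, and write $\ell:=H^k\ell_0$.

\medskip
\noindent\textbf{Boxes and active nodes.}
For $i\in\{0,\dots,H-1\}$, partition $\R^d$ into the boxes
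\[
i\ell\,(1,\dots,1)+H\ell\,\big(z+[0,1)^d\big),\qquad z\in\mathbb Z^d.
\]
An edge is \emph{cut} if it joins two nodes of $\VV_k$ in different boxes.
Choose the shift $i$ with the fewest cut edges.
The endpoints of the cut edges are the \emph{active nodes} and form $\VV_{k+1}$.
Every uncut edge, including every edge to the ground, belongs to exactly one box.

\medskip
\noindent\textbf{Stiffened energy.}
With the centers $c_Q$ of the boxes $Q$, define
\begin{align}\label{eq:stiff}
\widehat A_k(r):=\sum_Q\ \sum_{\substack{e=\{u,v\}\\ \text{belongs to }Q}}w_e|r_u-r_v|_{c_Q,H\ell}^2+\sum_{\substack{e=\{u,v\}\\ \text{is cut}}}w_e|r_u-r_v|_{x_e,H\ell}^2.
\end{align}
For nodes $v$ in $Q$, we represent $r_v$ by its coordinates $r_v^1,\dots,r_v^p$ in an orthonormal basis of $(\RR,|\cdot|_{c_Q,H\ell})$.
These are the entries of $r_v(c_Q)$ and the suitably scaled independent entries of $\nabla r_v$.

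Consider the graph of the uncut edges, where each box with an edge to the ground receives its own copy of $o$.
Let $L$ be its scalar Laplacian.
With the value zero at all copies of $o$, the first sum in \eqref{eq:stiff} is exactly
\begin{align}\label{eq:scalar}
L(r^1)+\dots+L(r^p).
\end{align}

\noindent\textbf{Coarse network.}
As terminals, we take the active nodes and the copies of $o$.
Since $\Net_k$ is connected, every component contains a terminal.
We apply Proposition~\ref{prop:scalar} with $M:=m$.
The network $\Net_{k+1}$ has the scale $H\ell$ and the nodes $\VV_{k+1}$, at their old positions.
Its edges are the cut edges and the edges of $\widetilde S$, with all copies of $o$ identified again.
We stop at the first index $K$ with $\VV_K=\emptyset$.

\medskip
\noindent\textbf{Schwarz operator.}
Applying $Z$ and $E$ to each of the $p$ coordinates gives operators $Z_k$ and $E_k$.
Here, $Z_k$ acts on the inactive nodes and is extended by zero, and $E_k$ maps $\RR^{\VV_{k+1}}$ to $\RR^{\VV_k}$.
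Starting from $B_K:=0$, we define
\begin{align}\label{eq:B}
M_k:=Z_k+E_kB_{k+1}E_k^\top,\qquad B_k:=q(M_kA_k)\,M_k.
\end{align}
The polynomial $q$ is such that $1-s\,q(s)$ is the Chebyshev polynomial of degree $\nu$ for the interval
\[
[\alpha,\beta]:=\big[(8\theta^2H^2)^{-1},\,12\theta^2\big],
\]
normalized to the value $1$ at $s=0$.
Thus, $B_k$ consists of $\nu$ Chebyshev steps for $A_k$ with the additive Schwarz preconditioner $M_k$.

\begin{theorem}\label{thm:network}
With probability at least $1-1/m$, the operator $B_0$ is symmetric and satisfies
\begin{align}\label{eq:netbound}
\tfrac12A_0^{-1}\le B_0\le\tfrac32A_0^{-1},
\end{align}
and its setup and each application take at most $m\,\tau(m)^C\log^C(2U)$ operations.
The constant $C$ depends only on $d$.
\end{theorem}

We prove \eqref{eq:netbound} in Section~\ref{sec:spectral} and the cost bound in Section~\ref{sec:cost}.
In both parts, we suppose that all calls of Proposition~\ref{prop:scalar} succeed.
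The probability of this event is estimated at the end.

\subsection{Proof of Theorem~\ref{thm:network} (spectral bounds)}\label{sec:spectral}
For $y\in\RR^{\VV_{k+1}}$, set
\[
\widehat S_k(y):=\min\{\widehat A_k(r):r|_{\VV_{k+1}}=y\}.
\]

\begin{lemma}\label{lem:level}
$\Net_{k+1}$ is a network of scale $H\ell$, and
\begin{gather}
\theta^{-1}A_k\le\widehat A_k\le\theta H^2A_k,\label{eq:L1}\\
(2\theta)^{-1}\widehat S_k\le A_{k+1}\le2\theta\,\widehat S_k,\qquad\widehat A_k(E_ky)\le2\widehat S_k(y).\label{eq:L2}
\end{gather}
\end{lemma}

\begin{proof}
If $e$ belongs to $Q$, then $|x_e-c_Q|_\infty\le H\ell$.
Hence, \eqref{eq:base} proves \eqref{eq:L1} edge by edge.

The second sum in \eqref{eq:stiff} involves only active nodes.
By \eqref{eq:scalar}, the minimization that defines $\widehat S_k$ decouples into $p$ scalar problems, so that
\[
\widehat S_k(y)=\sum_{i=1}^pS(y^i)+\sum_{e=\{u,v\}\text{ is cut}}w_e|y_u-y_v|_{x_e,H\ell}^2.
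\]
Proposition~\ref{prop:scalar}(iii) now gives the last inequality in \eqref{eq:L2}.

Replacing $S$ by $\widetilde S$ changes this form by a factor of at most $2$.
Each edge $e=\{u,v\}$ of $\widetilde S$ stays within one box $Q$, and it contributes its weight times $|y_u-y_v|_{c_Q,H\ell}^2$.
Moving the base point from $c_Q$ to $x_e$ costs a factor of at most $\theta$ and produces $A_{k+1}$.
This proves \eqref{eq:L2}.

All edges between nodes of $\VV_{k+1}$ have length at most $H\ell$ in the maximum norm.
Finally, $\widehat S_k$ is positive definite by \eqref{eq:L1}.
Hence, so is $A_{k+1}$, and $\Net_{k+1}$ is connected.
\end{proof}

\begin{proof}[Proof of \eqref{eq:netbound}]
We show by backward induction that $B_k$ is symmetric with $\frac12A_k^{-1}\le B_k\le\frac32A_k^{-1}$.
For $k=K$, there is nothing to prove.
Suppose that the claim holds for $k+1$.

\noindent\textbf{Step 1:}
Each $r\in\RR^{\VV_k}$ has a unique splitting $r=r^\circ+E_ky$, where $r^\circ$ vanishes at the active nodes and $y=r|_{\VV_{k+1}}$.
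The cut edges do not contribute to $\widehat A_k(r^\circ)$.
Thus, \eqref{eq:schwarz}, Proposition~\ref{prop:scalar}(ii), and the induction hypothesis give
\[
\tfrac23\,\Sigma\le M_k^{-1}(r)\le2\,\Sigma,\qquad\text{where }\Sigma:=\widehat A_k(r^\circ)+A_{k+1}(y).
\]
By the triangle inequality and \eqref{eq:L2},
\[
\widehat A_k(r)\le2\widehat A_k(r^\circ)+4\widehat S_k(y)\le8\theta\,\Sigma.
\]
Conversely, $\widehat S_k(y)\le\widehat A_k(r)$ implies that
\[
\Sigma\le2\widehat A_k(r)+4\widehat S_k(y)+2\theta\widehat S_k(y)\le(6+2\theta)\widehat A_k(r)\le4\theta\,\widehat A_k(r).
\]
With \eqref{eq:L1}, we obtain
\[
(12\theta^2)^{-1}A_k\le M_k^{-1}\le8\theta^2H^2A_k.
\]
Hence, the spectrum of $M_kA_k$ lies in $[\alpha,\beta]$.

\noindent\textbf{Step 2:}
We have $\sqrt{\beta/\alpha}=\sqrt{96}\,\theta^2H\le\nu$.
The standard estimate for Chebyshev polynomials gives
\[
|1-s\,q(s)|\le2\exp\big(-2\nu\sqrt{\alpha/\beta}\,\big)\le2e^{-2}<\tfrac12\quad\text{for all }s\in[\alpha,\beta].
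\]
The operator $B_k$ is symmetric, and the eigenvalues of $B_kA_k$ are the numbers $s\,q(s)$ with $s$ an eigenvalue of $M_kA_k$.
They lie in $[1/2,3/2]$, which completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:network} (cost)}\label{sec:cost}

\begin{lemma}\label{lem:count}
It holds that $m_{k+1}\le C_1m_k\log(m)/H\le m_k/\tau(m)$.
\end{lemma}

\begin{proof}
Let $e$ join $u,v\in\VV_k$.
In each coordinate, the half-open interval between $x_u$ and $x_v$ has length at most $\ell$, and so it contains at most one multiple of $\ell$.
Each multiple of $\ell$ is a box boundary for exactly one shift.
Hence, $e$ is cut for at most $d$ of the $H$ shifts, and the best shift cuts at most $dm_k/H$ edges.
In particular, $\#\VV_{k+1}\le2dm_k/H$.

Each component of the graph of uncut edges contains at most one copy of $o$.
Therefore, $t\le2\#\VV_{k+1}$ in Proposition~\ref{prop:scalar}, and
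\[
m_{k+1}\le dm_k/H+4cd\,m_k\log(m)/H.
\]
The claim follows from \eqref{eq:param}.
\end{proof}

\begin{proof}[Proof of the cost bound]
Write $\lambda:=\log m$ and $\sigma:=\log\tau(m)=\sqrt{\lambda\log\lambda}$.
Then $1\le\log\lambda\le\sigma$ and $(\lambda/\sigma)\log\lambda=\sigma$.
Lemma~\ref{lem:count} gives $m_k\le e^{-k\sigma}m$, so that $K\le\lambda/\sigma+1$.
The weights of $\Net_k$ lie in $[U_k^{-1},U_k]$ with $U_k:=(cm^3)^kU$.
Hence, $\log(mU_k)\lesssim\Lambda:=\lambda^2+\log U$ for all $k\le K$.

On level $k$, testing all shifts, sorting the nodes into boxes, and calling Proposition~\ref{prop:scalar} take $O(m_k(H+\Lambda^c))$ operations.
Since $\sum_km_k\lesssim m$ and $H\lesssim\tau(m)^2$, the setup satisfies the asserted bound.

Let $W_k$ be the cost of applying $B_k$.
By \eqref{eq:B}, we have $W_K=0$ and
\[
W_k\le\nu\,\big(W_{k+1}+C\,m_k\Lambda^c\big).
\]
In the product of the number of visits and the size of the next level, the parameter $H$ cancels:
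\begin{align}\label{eq:cancel}
\nu\,m_{k+1}\le10\,\theta^2C_1\lambda\,m_k=:C_2\lambda\,m_k.
\end{align}
It follows that
\[
W_0\lesssim\Lambda^c\sum_{k<K}\nu^{k+1}m_k\le\Lambda^c\,\nu\,K\,(C_2\lambda)^K\,m.
\]
We have $K\log(C_2\lambda)\lesssim(\lambda/\sigma+1)\log\lambda\le2\sigma$.
Moreover, $\nu K\lesssim\tau(m)^3$ and $\Lambda\lesssim\tau(m)^2\log(2U)$.
This proves the bound for $W_0$.

There are at most $\lambda/\sigma+1\le m$ calls of Proposition~\ref{prop:scalar}.
Given that the earlier ones have succeeded, each fails with probability at most $m^{-2}$.
The union bound completes the proof of Theorem~\ref{thm:network}.
\end{proof}

\section{Local multilevel diagonal preconditioner for linear elasticity}\label{sec:elast}

Let $B_\Omega$ be the operator of Theorem~\ref{thm:network} for the network $\Net_\Omega$ of Section~\ref{sec:transfer}, with $m:=(d+2)n$ and $U:=1$.
Let $e_1,\dots,e_d$ be the unit vectors.
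For a linear functional $g$ on $\XX$, define
\begin{align}\label{eq:P}
Pg:=\Pi B_\Omega\Pi^\top g+\sum_{j=0}^Jh_j^{2-d}\sum_{z\in\NN_j}\sum_{i=1}^dg(\varphi_{j,z}e_i)\,\varphi_{j,z}e_i.
\end{align}
The first term contains the levels below $\TT_0$.
The second is the local multilevel diagonal scaling on the levels from $\TT_0$ to $\TT$.
Let $\mathbf A$ be the stiffness matrix of $a$.

\begin{theorem}\label{thm:main}
Let $\TT$ be admissible, and suppose \eqref{eq:a0}.
With probability at least $1-1/n$, the operator $P$ satisfies
\begin{align}\label{eq:main}
\lambda_{\min}\,a(v,v)\le a(P\mathbf Av,v)\le\lambda_{\max}\,a(v,v)\quad\text{for all }v\in\XX,
\end{align}
and its setup and each application take $O(N+n\,\tau(n)^C)$ operations.
The constants $\lambda_{\min},\lambda_{\max}>0$ and the constant in $O(\cdot)$ depend only on $d$ and $\kappa$, and $C$ depends only on $d$.
\end{theorem}

Suppose that the conclusions of Theorem~\ref{thm:network} hold for $B_\Omega$.
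By \eqref{eq:schwarz}, we then have
\begin{align}\label{eq:Pinv}
P^{-1}(v)\simeq\min\Big\{A_\Omega(r)+\sum_{j=0}^J\sum_{z\in\NN_j}h_j^{d-2}|c_{j,z}|^2\Big\}.
\end{align}
The minimum is taken over all $r\in\RR^{\TT_0}$ and $c_{j,z}\in\R^d$ with
\begin{align}\label{eq:split}
v=\Pi r+\sum_{j=0}^Jw_j,\qquad w_j:=\sum_{z\in\NN_j}c_{j,z}\varphi_{j,z}.
\end{align}
The lower and upper bounds in \eqref{eq:main} are equivalent to $P^{-1}(v)\lesssim a(v,v)$ and $a(v,v)\lesssim P^{-1}(v)$, respectively.

\subsection{Proof of Theorem~\ref{thm:main} (lower bound)}
Given $v\in\XX$, choose $r:=(\rho_Tv)_{T\in\TT_0}$.
Apply Lemma~\ref{lem:local} to each component of $v-\Pi r$.
This gives a splitting \eqref{eq:split}, and Lemma~\ref{lem:transfer}(ii) shows that
\[
P^{-1}(v)\lesssim A_\Omega(r)+\norm{v-\Pi r}{H^1(\Omega)}^2\lesssim a(v,v).\eqno\square
\]

\subsection{Proof of Theorem~\ref{thm:main} (upper bound and cost)}
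\mbox{}

\noindent\textbf{Step 1:}
Consider any splitting \eqref{eq:split}.
The function $w_j$ is continuous and piecewise affine on $\UU_j$.
For $z\in\NN_j$, the support of $\varphi_{j,z}$ has volume $\simeq h_j^d$.
Summing the second inequality in \eqref{eq:bpx} over $T\in\TT_0$, we get
\[
\Big\|\sum_jw_j\Big\|_{H^1(\Omega)}^2\lesssim\sum_jh_j^{-2}\norm{w_j}{L^2(\Omega)}^2\lesssim\sum_j\sum_{z\in\NN_j}h_j^{d-2}|c_{j,z}|^2.
\]
We have $a(w,w)\lesssim\norm{w}{H^1(\Omega)}^2$ for all $w\in\XX$.
With Lemma~\ref{lem:transfer}(i) and \eqref{eq:Pinv}, this proves $a(v,v)\lesssim P^{-1}(v)$.

\noindent\textbf{Step 2:}
The function $\varphi_{j-1,z}$ equals $\varphi_{j,z}$ plus one half of the hat functions at the new midpoints of the edges at $z$.
Hence, restriction and prolongation between $\TT_{j-1}$ and $\TT_j$ can be done in place with $O(\#(\TT_j\setminus\TT_{j-1}))$ operations.
One downward and one upward sweep evaluate the second term of \eqref{eq:P} with $O(N)$ operations.
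They also provide the transfer between $\TT$ and $\TT_0$.
On $\TT_0$, the maps $\Pi$ and $\Pi^\top$ cost $O(n)$, and Theorem~\ref{thm:network} bounds the cost of $B_\Omega$.\hfill$\square$

\section{Iterative solution}\label{sec:solver}

\begin{corollary}\label{cor:solver}
With probability at least $1-1/n$, the following holds for all right-hand sides $f$ and all $0<\delta\le1/2$.
The conjugate gradient method for \eqref{eq:discrete}, preconditioned by $P$ and started at zero, returns $\widetilde u\in\XX$ with
\[
a(u-\widetilde u,u-\widetilde u)\le\delta^2a(u,u)
\]
after $O(\log(1/\delta))$ steps.
The total cost, including the setup, is bounded by \eqref{eq:intro}.
\end{corollary}

\begin{proof}
By \eqref{eq:main}, the condition number of $P\mathbf A$ is at most $\lambda_{\max}/\lambda_{\min}$.
Each step applies $P$ and $\mathbf A$ once.
The matrix $\mathbf A$ is sparse up to a term of rank $p$, so that it is applied with $O(N)$ operations.
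\end{proof}

The \emph{truss} on $\TT_0$ has a bar of stiffness $\gamma_{zz'}\in[\kappa^{-1},\kappa]$ along each edge $zz'$ of the mesh.
Its energy is
\[
a_0(v,v):=\sum_{zz'}\gamma_{zz'}\,\frac{\big((v(z)-v(z'))\cdot(z-z')\big)^2}{|z-z'|^3}.
\]

\begin{corollary}\label{cor:truss}
Suppose {\rm(M1)--(M2)}, and let $0<\delta\le1/2$.
For every equilibrated load, the stiffness system of the truss on $\TT_0$ can be solved to relative accuracy $\delta$ in the energy seminorm with $n^{1+o(1)}\log(1/\delta)$ operations, with probability at least $1-1/n$.
\end{corollary}

\begin{proof}
If $zz'$ is an edge of $T$, then $(v(z)-v(z'))\cdot(z-z')=(z-z')^\top\eps(v)|_T\,(z-z')$.
A symmetric matrix is determined by these values on the edges of a simplex.
By (M1) and compactness, the contributions of the edges of $T$ thus sum to a quantity $\simeq\norm{\eps(v)}{L^2(T)}^2$.
Each bar lies in boundedly many elements, so that \eqref{eq:a0} holds with a larger $\kappa$.
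We apply Corollary~\ref{cor:solver} with $\TT=\TT_0$ and $\Gamma_D=\emptyset$, and we use that $a_0\le a$ and $a(u,u)=a_0(u,u)$.
\end{proof}

\begin{remark}\rm
For $\TT=\TT_0$, the proofs use the absence of overlaps only to bound the number of elements at a vertex.
Corollary~\ref{cor:truss} therefore also covers overlapping trusses of bounded vertex degree.
Moreover, Theorem~\ref{thm:network} applies directly to frames with rigid joints in which the energy of each beam segment is uniformly equivalent to a term of \eqref{eq:network}.
The stiffnesses of different segments then enter only through the factor $\log^C(2U)$.
\end{remark}

\begin{remark}\rm
The constants are not uniform in the incompressible limit, and the initial mesh must be quasi-uniform.
We count arithmetic operations and do not analyze rounding errors.
The parameters \eqref{eq:param} are chosen for the asymptotic bound, and we report no numerical experiments.
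The logarithmic loss per level in \eqref{eq:cancel} forces us to use few levels and a large $H$.
Whether $\tau(n)^C$ can be replaced by a power of $\log n$ remains open.
\end{remark}

\end{document}
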